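\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\al}{\alpha}

\begin{document}

\centerline{\bf UNIQUENESS OF BLOW-UPS IN THE YANG-MILLS FLOW}
\bigskip
\noindent{\it Mathematics Subject Classification: 53C07, 58E15, 58J35}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

Over a compact manifold of dimension at most four the Yang-Mills flow has no finite time singularities \cite{ra,wa}, but in higher dimensions they do form \cite{na}. Weinkove \cite{we} used Hamilton's monotonicity formula \cite{ha} to show that blow-ups of a rapidly forming (Type I) singularity have a subsequence converging, modulo gauge, to a non-flat homothetically shrinking soliton. Blow-up limits at general singularities were studied in \cite{ks2,cch}, again along subsequences. Full convergence is known for small equivariant perturbations of the explicit solitons of \cite{we}; see \cite{ds,gs}. We know of no general result showing that the limit is independent of the subsequence.

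For the mean curvature flow, uniqueness is known when the limit is compact \cite{sc}, cylindrical \cite{cm2} or asymptotically conical \cite{cs}, and has been announced at the first singular time of embedded surfaces in $\R^3$ \cite{oa}. For the Ricci flow see \cite{fl,lyz}. These results rest on a description of the soliton at infinity, and Yang-Mills solitons have not been classified. Nevertheless we prove, under Weinkove's hypothesis alone, that the limit is unique at every point in dimension five, and outside a set of codimension six in every dimension.

We fix some notation. Let $M$ be a compact Riemannian manifold of dimension $n\ge5$, and $E$ a vector bundle over $M$ with compact structure group $G\subset SO(r)$. Let $A(t)$, $0\le t<T$, be a smooth solution of $\partial_tA=-D^*F$. Given $X\in M$, choose normal coordinates at $X$ and a frame of $E_X$. For small $\lambda>0$, trivialize $E$ near $X$ by transporting this frame along radial geodesics with the connection $A(T-\lambda^2)$, and set
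$$A^\lambda(x,t)=\lambda A(\lambda x,T+\lambda^2t).$$
No further gauge transformations will be needed.

A connection $B$ on $\R^m$ is in \emph{radial gauge} if $\iota_xB=x^iB_i=0$. We call such a $B$ a \emph{profile} if
$$S(B):=D_B^*F_B+\tfrac12\iota_xF_B=0 .$$
Then $|t|^{-1/2}B(x/\sqrt{|t|})$ is a homothetically shrinking soliton. A profile is \emph{decaying} if $|F_B|\to0$ at infinity. We write $B\times\R^k$ for its pull-back to $\R^{m+k}$. For a connection $A$ on $\R^m$ define
$$\LL_A=D_iD_i-\tfrac12x^iD_i,\qquad (J_Aa)_j=-\LL_Aa_j+\tfrac12a_j-2[a_i,F_{ij}].$$
If $B$ is a non-flat decaying profile, the forms $\iota_eF_B$, $e\in\R^m$, give an $m$-dimensional space of eigenfunctions of $J_B$ in $L^2(e^{-|x|^2/4}dx)$ with eigenvalue $-\frac12$. We call $B$ \emph{non-resonant} if this is the whole eigenspace.

Say that $X$ is a \emph{point of convergence} if there are a homothetically shrinking soliton $\overline A$ and a constant $\mu>0$ such that $A^\lambda\to\overline A$ in $C^\infty$ on compact subsets of $\R^n\times(-\infty,0)$ as $\lambda\to0$, and
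$$\|A^\lambda(\cdot,-1)-\overline A(\cdot,-1)\|_{C^j(K)}\le C_{j,K}|\log\lambda|^{-\mu}$$
for all $j$ and all compact $K$. If $X$ is singular, then $\overline A$ is not flat, by \cite{we}.

\bigskip
\noindent{\bf Main Theorem.} {\it Let $A$ be a smooth solution of the Yang-Mills flow on $M$ for $0\le t<T$, with $(T-t)|F|\le C$.
\begin{enumerate}
\item[(a)] If $n=5$, every point of $M$ is a point of convergence.
\item[(b)] If $n\ge6$, every point outside a set of Hausdorff dimension at most $n-6$ is a point of convergence.
\item[(c)] In any dimension, $X$ is a point of convergence if the profile of one subsequential limit at $X$ is decaying, or is a rotation of $B\times\R^{n-m}$ with $m\in\{5,6\}$ and $B$ non-flat, decaying and non-resonant.
\end{enumerate}}

The singular set has dimension at most $n-5$, and this is the dimension of the singular set of the product solitons in section 6. Parts (a) and (b) assume no symmetry, stability or integrability. We do not prove uniqueness at \emph{every} point when $n\ge6$; section 6 describes what remains open.

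The outline is as follows. Section 2 contains estimates for the Gaussian energy. In section 3 we prove a \L ojasiewicz inequality near a decaying profile. This follows Simon's method \cite{si1}, used in gauge theory in \cite{ra,ya}, with a cut-off at the Gaussian scale as in \cite{cm2,cs}. In section 4 we extend the inequality to products. The main point is that the failure of translation invariance enters \emph{quadratically}. In section 5 we show that nearby points of equal density control this term, and prove the main theorem. The idea of combining an inequality on cross-sections with nearby points of high density comes from Simon's work on rectifiability \cite{si2}, and the covering argument follows Cheeger and Naber \cite{cn}. Section 6 gives examples.

\section{Estimates on the Gaussian energy}

Let $\rho=(4\pi)^{-n/2}e^{-|x|^2/4}$ and $\jx=(1+|x|^2)^{1/2}$. The norms $\|\cdot\|_p$, $\|\cdot\|=\|\cdot\|_2$, $\|\cdot\|_{H^1}$ and the product $\langle\cdot,\cdot\rangle$ are taken with respect to $\rho\,dx$. Recall that $H^1\subset L^2$ is compact. With $|F|^2=\sum_{i<j}|F_{ij}|^2$, put
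$$\F_p(A)=\frac12\int|F|^2\rho(x-p)\,dx,\qquad \F=\F_0,\qquad Q_A(e,e')=\langle\iota_eF,\iota_{e'}F\rangle .$$
For a subspace $V$ let $\nu_V^2$ be the trace of $Q_A$ on $V$. The gradient of $\F$ is $S$, and gauge invariance gives $\langle S(A),D_A\phi\rangle=0$. The Bianchi identity gives
\begin{equation}\label{weitz}
(DS)_{ij}=-\LL_AF_{ij}+F_{ij}-2[F_{ik},F_{kj}],\qquad J_A(\iota_eF)=-\tfrac12\iota_eF+\iota_eDS .
\end{equation}

Fix constants $\Lambda_j$, and let $\CC_n$ be the set of smooth connections on $\R^n$ in radial gauge with $|D^jF|\le\Lambda_j$ for all $j\ge0$. Our constants may depend on the $\Lambda_j$. Call a family of tensors \emph{tame} if each partial derivative is bounded by a polynomial, uniformly over the family. The formula
\begin{equation}\label{radial}
A_j(x)=\int_0^1s\,x^iF_{ij}(sx)\,ds
\end{equation}
and induction show that $\CC_n$ is tame. So $\CC_n$ is compact in $C^\infty_{loc}$, and $\F$, $\|S\|$ and $Q$ are continuous on it. Throughout, $\al$ denotes an arbitrary number in $(0,1)$, on which constants may depend.

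\begin{lemma}\label{interp}
Let $u$ range over a tame family, with a number $0<\epsilon\le C$ attached to each member, and let $p\ge2$. The following are equivalent, with uniform constants:
\begin{enumerate}
\item[(i)] $\|u\|_p\le C\epsilon^\al$ for every $\al$;
\item[(ii)] $|\partial^ju|\le C\epsilon^\al\jx^Ne^{|x|^2/4p}$ for every $j$ and $\al$, with $N=N(j,\al)$.
\end{enumerate}
They imply $\|\jx^l\partial^ju\|_q\le C\epsilon^{\al p/q}$ for all $j,l,\al$ and $p\le q<\infty$.
\end{lemma}
\begin{proof}
On the ball of radius $\jx^{-1}$ about $x$, the weight is comparable to $\rho(x)$. So (i) bounds the unweighted $L^p$ norm there by $C\epsilon^\al e^{|x|^2/4p}$. Gagliardo-Nirenberg interpolation with a high derivative gives (ii). A geometric mean of (ii) and the polynomial bound gives
$$|\partial^ju|\le C\jx^{N'}\big(\epsilon^\al e^{|x|^2/4p}\big)^{\al p/q}.$$
Since $\al<1$ is arbitrary, this gives the last assertion, and hence (i).
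\end{proof}

We then say that $u$ is \emph{$(\epsilon,p)$-small}. In particular $S$ is $(\delta,2)$-small whenever $\|S\|\le\delta$.

\begin{lemma}\label{lp}
For $A\in\CC_n$, $|e|=1$ and $p\in\{3,4\}$ we have $\|\iota_eF\|_p\le C(\|\iota_eF\|+\|DS\|_p)$.
\end{lemma}
\begin{proof}
Let $v=\iota_eF$ and $h=|v|^{p/2}$. Pairing the second equation of (\ref{weitz}) with $|v|^{p-2}v$ gives $\|\nabla h\|^2\le C\|h\|^2+C\|DS\|_p^p$. By compactness of $H^1\subset L^2$, for every $\eta>0$ we have $\|h\|^2\le\eta\|\nabla h\|^2+C_\eta\|h\|_1^2$. Finally $\|h\|_1^2\le\|v\|^p$, as $p\le4$.
\end{proof}

Part (a) of the next lemma, and the formula behind part (c), are familiar from \cite{cz,ks1}, which follow \cite{cm1}.

\begin{lemma}\label{ident}
Let $A\in\CC_n$.
\begin{enumerate}
\item[(a)] If $n\le4$ and $S=0$, then $F=0$.
\item[(b)] If $|e|=1$, then $\big|\int(|x|^2-2n+8)|\iota_eF|^2\rho\,\big|\le C\|S\|$.
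\item[(c)] If $|p|\le1$, then $Q_A(p,p)\le C(\F(A)-\F_p(A)+C\|S\|)^\al$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a polynomial vector field $\xi$, integration by parts and the Bianchi identity give
$$\langle S,\iota_\xi F\rangle=\int\Big(\partial_i\xi^k\,F_{ij}\cdot F_{kj}-\tfrac12\big(\operatorname{div}\xi-\tfrac12x\cdot\xi\big)|F|^2\Big)\rho .$$
Put $q=|x|^2-2n+8$. For $\xi=x$ the right side is $\frac14\int q|F|^2\rho$, which proves (a).

Next let $z=x\cdot e$ and $\xi=(z^2-2)x-zqe$. The symmetric part of $\partial\xi$ is $(z^2-2)I-q\,e\otimes e$, and $\operatorname{div}\xi-\frac12x\cdot\xi=4(z^2-2)$. The right side is therefore $-\int q|\iota_eF|^2\rho$, which proves (b).

For (c), let $\rho_s=\rho(x-sp)$. Then
$$\frac{d}{ds}\F_{sp}=\int F\cdot D(\iota_pF)\,\rho_s=\int\Big(S\cdot\iota_pF-\frac s2|\iota_pF|^2\Big)\rho_s .$$
For $0\le s\le1$ we have $\|\rho_s/\rho\|\le C$, and for $s\le\jx^{-1}$ we have $\rho_s\ge c\rho$. Integrating in $s$,
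$$c\int\jx^{-2}|\iota_pF|^2\rho\le\F-\F_p+C\|S\|.$$
As $F$ is bounded, H\"older's inequality gives (c).
\end{proof}

Now let $A(t)$ be as in the main theorem. By \cite[Theorem 2.2 and section 3]{we},
\begin{equation}\label{typeI}
|D^jF|\le C_j(T-t)^{-1-j/2}\qquad\text{for all } j.
\end{equation}
Let $\pi(x)=\exp_X(\chi(|x|)x)$, where the cut-off $\chi$ equals $1$ on $[0,r_0]$ and $0$ beyond $2r_0$, and $r_0$ is small and fixed. Write $\lambda=e^{-\tau/2}$. Let $\hat A(\tau)=\hat A_X(\tau)$ be the pull-back of $A(T-\lambda^2)$ by $x\mapsto\pi(\lambda x)$, in the radial gauge determined by our frame of $E_X$. It equals $A^\lambda(\cdot,-1)$ for $|x|\le r_0/\lambda$. By (\ref{typeI}) it lies in $\CC_n$, with $\Lambda_j$ independent of $X$ and of $\tau\ge\tau_0$.

Since the Lie derivative of a connection $A$ along $x$ is $\iota_xF+D(\iota_xA)$, we find
\begin{equation}\label{flow}
\partial_\tau\hat A=-S(\hat A)+\mathcal E-D\omega,\qquad |D^j\mathcal E|\le C_j\lambda^2\jx^2,\qquad\omega(0)=0 .
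\end{equation}
Here $\omega$ collects the gauge terms. For $|x|\le r_0/\lambda$, the error $\mathcal E$ comes from $g_{ij}(\lambda x)-\delta_{ij}$. Elsewhere it is bounded, with its covariant derivatives, and $\lambda^2|x|^2\ge r_0^2$. Contracting (\ref{flow}) with $x$ shows that $\omega(x)=\int_0^1x^i(\mathcal E-S)_i(sx)\,ds$. Put
$$\sigma(\tau)=\|S(\hat A(\tau))\|+\lambda .$$
Lemma \ref{interp} gives, for compact $K$,
\begin{equation}\label{speed}
\|\partial_\tau\hat A\|_{C^j(K)}\le C_{j,K}\,\sigma^\al .
\end{equation}
Also $\frac{d}{d\tau}\F(\hat A)=-\|S\|^2+\langle S,\mathcal E\rangle\le-\frac12\|S\|^2+C\lambda^4$, which is a form of Hamilton's monotonicity formula. So the density $\Theta(X)=\lim_{\tau\to\infty}\F(\hat A_X(\tau))$ exists. After increasing $\tau_0$, independently of $X$, we have
\begin{equation}\label{mono}
H:=\F(\hat A)-\Theta(X)+\lambda^2>0,\qquad H'\le-\tfrac14\sigma^2,\qquad H\to0 .
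\end{equation}

\begin{lemma}\label{five}
Every profile $B\in\CC_5$ is decaying.
\end{lemma}
\begin{proof}
Suppose that $|F_B(x_i)|\ge c>0$, with $|x_i|\to\infty$ and $x_i/|x_i|\to e$. The soliton generated by $B$ satisfies $|D^jF|\le\Lambda_j|t|^{-1-j/2}$ and $|\iota_xF|=2|t||D^*F|\le C|t|^{-1/2}$. Translate it by $x_i$, and use the radial gauge at $t=-1$. A subsequence converges to a flow on $\R^5\times(-\infty,0)$ with the same bounds on $D^jF$, with $\iota_eF=0$, and with $F(0,-1)\ne0$.

The rescaled slices of this flow lie in $\CC_5$ for all $\tau\in\R$, and satisfy $\frac d{d\tau}\F=-\|S\|^2$. Since $\F$ is bounded, they converge along some sequence $\tau_i\to-\infty$ to a profile with $\F>0$ and $\iota_eF=0$. This profile is pulled back from $\R^4$, contradicting Lemma \ref{ident}(a).
\end{proof}

\section{Solitons with decaying curvature}

\begin{theorem}\label{loj}
Let $B\in\CC_m$ be a decaying profile. There are constants $C$ and $\theta>0$ such that, for all $A$ in a neighbourhood of $B$ in $\CC_m$,
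$$|\F(A)-\F(B)|\le C\|S(A)\|^{1+\theta}.$$
\end{theorem}

Note that $A$ is not assumed to decay. Let $\BB^j_s$ be the space of $C^j$ functions whose derivatives of order at most $j$ are $O(\jx^{-s})$, with the weighted supremum norm. Write $\LL=\Delta-\frac12x\cdot\nabla$.

\begin{proof}
Fix $\beta\in(0,1)$, to be chosen at the end. Let $\delta>\|S(A)\|$ be small. No constant will depend on $\delta$. Define $R$ by $e^{-R^2/8}=\delta^\beta$, and put $R_1=R+\sqrt R$.

\medskip
\noindent\emph{Step 1. Decay up to radius $R$.} By Lemma \ref{interp} with $\al>\beta$, we have $|DS|\le R^{-2}$ for $|x|\le R_1$. On this ball, (\ref{weitz}) shows that $u=|F_A|$ satisfies, wherever it is positive,
$$\LL u\ge u-c_0u^2-R^{-2},\qquad |x\cdot\nabla u|\le C_1 .$$
The second bound holds because every term of (\ref{weitz}) other than $x^iD_iF$ is bounded.

Put $\epsilon_0=1/(16c_0)$. Choose $r_1>8C_1/\epsilon_0$ so large that, for $|x|\ge r_1$,
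$$|F_B|<\epsilon_0/4,\qquad \LL|x|^{-7/4}\le\tfrac{15}{16}|x|^{-7/4},\qquad\LL e^{|x|}\le0 .$$
For $A$ near $B$ we have $u<\epsilon_0/4$ on $r_1\le|x|\le r_1+2$. Let $r\le R_1$ be maximal such that $u\le\epsilon_0$ on $r_1\le|x|\le r$. On this annulus the maximum principle for $\LL-\frac{15}{16}$ gives
$$u\le\frac{\epsilon_0}4\Big(\frac{r_1}{|x|}\Big)^{7/4}+\epsilon_0e^{|x|-r}+2R^{-2}.$$
Thus $u<\epsilon_0/2$ on $|x|=r-2$. The bound on $x\cdot\nabla u$ then gives $u<3\epsilon_0/4$ on $|x|=r$. Hence $r=R_1$, and $|F|\le C\jx^{-7/4}$ for $|x|\le R+2$.

Interpolating on unit balls, we get $|D^jF|\le C_j\jx^{-3/2}$ for $|x|\le R+1$. By (\ref{radial}) and induction,
$$|\partial^jA|\le C_j\jx^{-1/2}\qquad\text{for } |x|\le R+1 .$$
Taking $A=B$ and $\delta\to0$, we see that $B$ satisfies these bounds everywhere.

Let $a=\chi_R(A-B)$, where $\chi_R$ is a standard cut-off equal to $1$ for $|x|\le R$ and $0$ for $|x|\ge R+1$. Then $\iota_xa=0$. Moreover $a$ is bounded in $\BB^1_{1/2}$, and tends to zero locally as $A\to B$. So $a$ is as small as we wish in $\BB^1_{1/4}$. Estimating the Gaussian tails,
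\begin{equation}\label{cut}
\|S(B+a)\|\le C\delta^{\beta^2},\qquad|\F(A)-\F(B+a)|\le C\delta^{2\beta^2}.
\end{equation}

\medskip
\noindent\emph{Step 2. Choice of gauge.} Mehler's formula
$$e^{t\LL}f(x)=\int f\big(e^{-t/2}x+\sqrt{1-e^{-t}}\,y\big)\rho(y)\,dy$$
gives, for $f$ in the unit ball of $\BB^0_s$,
\begin{equation}\label{mehler}
|e^{t\LL}f|\le C\langle e^{-t/2}x\rangle^{-s},\qquad|\partial e^{t\LL}f|\le\frac{Ce^{-t/2}}{\sqrt{1-e^{-t}}}\langle e^{-t/2}x\rangle^{-s}.
\end{equation}
If $\int f\rho=0$, the second bound also gives $|e^{t\LL}f|\le Ce^{-t/2}\jx$ for $t\ge1$.

Let $\mathcal W$ be the Banach space of bounded $C^1$ functions $\xi:\R^m\to\mathfrak g$ with $\partial\xi$ and $\LL\xi$ in $\BB^0_{1/4}$. Integrating the above bounds in $t$ shows that $\LL:\mathcal W\to\BB^0_{1/4}$ maps onto the functions of mean zero. Its kernel consists of the constants, so it is Fredholm of index zero.

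Since $\iota_xB=0$, the difference $\LL_B-\LL$ is a first order operator with coefficients in $\BB^0_{1/2}$. By interior elliptic estimates it is compact from $\mathcal W$ to $\BB^0_{1/4}$. So $\LL_B$ is also Fredholm of index zero. Integrating by parts, its kernel is the space $\mathfrak h$ of $D_B$-parallel sections, and its range is $\mathfrak h^\perp$.

Let $D^\dagger=D_B^*+\frac12\iota_x$ be the Gaussian adjoint of $D_B$. For $g=e^\xi$ put $b=g\cdot(B+a)-B=gag^{-1}-(D_Bg)g^{-1}$. When $\iota_xa=0$,
$$D^\dagger b=(\LL_Bg)g^{-1}-\sum_i\big((D_{B,i}\,g)g^{-1}\big)^2+D_B^*(gag^{-1}).$$
This is a smooth map of $(\xi,a)\in\mathcal W\times\{a\in\BB^1_{1/4}:\iota_xa=0\}$ into $\mathfrak h^\perp\subset\BB^0_{1/4}$. Its $\xi$-derivative at the origin is $\LL_B$. The implicit function theorem gives a small $\xi$ with $D^\dagger b=0$, and then $\|b\|_\infty$ is small.

By interior estimates on balls of radius $\jx^{-1}$, the form $b$ is smooth and its derivatives grow at most polynomially. The same holds for the solutions constructed in the next step. This justifies the integrations by parts below, and is used only qualitatively.

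\medskip
\noindent\emph{Step 3. Reduction to finite dimensions.} For any $b$ define
$$\mathcal M(b)=S(B+b)+D_{B+b}D^\dagger b .$$
The two terms are orthogonal, so $\|S(B+b)\|\le\|\mathcal M(b)\|$. The nonlinear terms containing $x$ cancel, and
$$\mathcal M(b)=J_Bb+N(b),\qquad N(b)=b*\partial b+B*b*b+b*b*b .$$
Here $J_B=\frac12-\LL+P$, where $P:\BB^1_0\to\BB^0_{1/2}$ is bounded. On $L^2$, the operator $J_B$ is self-adjoint with compact resolvent. By (\ref{mehler}), $\mathcal R=(\frac12-\LL)^{-1}$ maps $\BB^0_s$ to $\BB^1_s$ for $0\le s<1$. Together with interior estimates, this shows that $\mathcal RP$ is compact on $\BB^1_0$.

Let $\Pi$ be the $L^2$ projection onto the finite dimensional space $\mathcal K=\ker J_B\cap\BB^1_0$. Then $I+\mathcal R(P+\Pi)$ is injective on $\BB^1_0$, and hence invertible. It follows that $J_B+\Pi$ has dense range in $L^2$. Being self-adjoint with compact resolvent, it is invertible there too, and
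\begin{equation}\label{coer}
\|c\|_{H^1}\le C\|(J_B+\Pi)c\|.
\end{equation}

The map $N:\BB^1_0\to\BB^0_0$ is a continuous polynomial. By the analytic implicit function theorem, there is an analytic family $b_\zeta\in\BB^1_0$, defined for small $\zeta\in\mathcal K$, with
$$b_0=0,\qquad\mathcal M(b_\zeta)+\Pi b_\zeta=\zeta .$$
The function $f(\zeta)=\F(B+b_\zeta)$ is real analytic. By \L ojasiewicz's inequality \cite{lo}, there is $\theta_0\in(0,1]$, depending only on $B$, such that $|f(\zeta)-f(0)|\le C|\nabla f(\zeta)|^{1+\theta_0}$ near $0$.

Now take $b$ from Step 2, and put $\zeta=\Pi b$, $c=b-b_\zeta$ and $\delta_1=\|S(B+b)\|$. Then
$$(J_B+\Pi)c=S(B+b)-N(b)+N(b_\zeta),$$
$$\|N(b)-N(b_\zeta)\|\le C\big(\|b\|_\infty+\|b_\zeta\|_{\BB^1_0}\big)\|c\|_{H^1}.$$
So (\ref{coer}) gives $\|c\|_{H^1}\le C\delta_1$. Since $\mathcal M(b_\zeta)=\Pi c$, we obtain $\|S(B+b_\zeta)\|\le C\delta_1$, and therefore $|\nabla f(\zeta)|\le C\delta_1$. As $c$ and the curvature of $B+b_\zeta$ are bounded,
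$$|\F(B+b)-f(\zeta)|\le|\langle S(B+b_\zeta),c\rangle|+C\|c\|_{H^1}^2\le C\delta_1^2 .$$
By gauge invariance and (\ref{cut}), $|\F(A)-\F(B)|\le C\delta^{\beta^2(1+\theta_0)}$. Choose $\beta$ so that this exponent exceeds $1$, and let $\delta$ decrease to $\|S(A)\|$.
\end{proof}

\section{Products with Euclidean space}

Write $x=(y,z)\in\R^m\times\R^k$, where $n=m+k$, and let $V_0=\{0\}\times\R^k$.

\begin{theorem}\label{prod}
Let $B\in\CC_m$ be a decaying profile. There are constants $C$ and $\theta>0$ such that, for all $A$ near $B\times\R^k$ in $\CC_n$,
$$|\F(A)-\F(B)|\le C\big(\|S(A)\|+\nu_{V_0}^2\big)^{1+\theta}.$$
\end{theorem}
\begin{proof}
Let $\epsilon>\|S(A)\|+\nu_{V_0}^2$ be small. By Lemmas \ref{interp} and \ref{lp}, $\|\iota_eF\|_4\le C\epsilon^{\al/2}$ for unit vectors $e\in V_0$.

Let $A^0\in\CC_m$ be the restriction of $A$ to $z=0$, regarded also as a connection on $\R^n$. Change gauge by parallel transport along the rays $s\mapsto\phi_s(y,z)=(y,sz)$. In this gauge
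$$w^0:=A-A^0=\int_0^1\phi_s^*(\iota_{z\cdot\partial_z}F)\,\frac{ds}s .$$
Since $D_{A^0}=D_A-[w^0,\cdot\,]$, induction shows that each $D_{A^0}$-derivative of $w^0$ is bounded by a polynomial in $z$ alone. In particular $A$ is tame in this gauge. So $\iota_eF$ is $(\epsilon^{1/2},4)$-small for unit $e\in V_0$. By Lemma \ref{interp}(ii) and $|\phi_s(x)|\le|x|$, so is $w^0$.

Let $\bar w$ be the Gaussian average over $z$ of the $dy$-components of $w^0$. Put
$$A^1=A^0+\bar w,\qquad w=A-A^1 .$$
All $D_{A^0}$-derivatives of $\bar w$ are bounded. So the radial gauge form of $A^1$ lies in $\CC_m$, after enlarging the $\Lambda_j$. By Lemma \ref{interp}(ii), both $\bar w$ and $w$ are $(\epsilon^{1/2},4)$-small. In particular $A^1\to B$ as $A\to B\times\R^k$ and $\epsilon\to0$. By construction, $w$ is orthogonal to every form pulled back from $\R^m$.

Let $S'$ be the linearization of $S$ at $A^1$. Then
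$$S(A)=S(A^1)+S'w+N_1,\qquad|N_1|\le C\big(\jx|w|^2+|w||D_{A^1}w|+|w|^3\big).$$
Lemma \ref{interp} gives $\|N_1\|\le C\epsilon^\al$. The operator $S'$ is symmetric and preserves forms pulled back from $\R^m$. Hence $S'w$ is orthogonal to all such forms, and in particular to $S(A^1)$. We conclude that
$$\|S(A^1)\|\le C\epsilon^\al .$$

Finally, consider $h(s)=\F(A^1+sw)$. On $[0,1]$ we have
$$|h'''|\le C\int\big(|D_{A^1}w||w|^2+|w|^4\big)\rho\le C\epsilon^{3\al/2}.$$
The derivatives $h'(0)=\langle S(A^1),w\rangle$ and $h'(1)=\langle S(A),w\rangle$ satisfy the same bound. By the trapezoidal rule, $|\F(A)-\F(A^1)|\le C\epsilon^{3\al/2}$. Apply Theorem \ref{loj} to $A^1$, take $\al$ close to $1$, and let $\epsilon$ decrease to $\|S(A)\|+\nu_{V_0}^2$.
\end{proof}

\begin{theorem}\label{global}
Let $n\ge5$. There are a finite set $\mathcal V\subset\R$ and constants $C$ and $\theta\in(0,1)$ such that, for every $A\in\CC_n$ and every $(n-5)$-dimensional subspace $V$,
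$$\operatorname{dist}(\F(A),\mathcal V)\le C\big(\|S(A)\|+\nu_V^2\big)^{1+\theta}.$$
\end{theorem}
\begin{proof}
By rotation we may assume that $V=V_0$. The right side vanishes on a compact subset of $\CC_n$. This subset consists of products $B\times\R^{n-5}$ with $B$ a profile in $\CC_5$, and each such $B$ is decaying by Lemma \ref{five}. Cover it by finitely many open neighbourhoods given by Theorem \ref{prod}, and let $\mathcal V$ consist of the corresponding values $\F(B)$. Outside these neighbourhoods the right side has a positive lower bound, and the left side is bounded.
\end{proof}

In the non-resonant case the term $\nu_V^2$ can be removed. As for cylinders in the mean curvature flow \cite{cm2,zh}, the reason is a second order obstruction. Here it is supplied by Lemma \ref{ident}(b).

\begin{theorem}\label{nonres}
Let $m\in\{5,6\}$, and let $B\in\CC_m$ be a non-flat, decaying, non-resonant profile. There are constants $C$ and $\theta>0$ such that $|\F(A)-\F(B)|\le C\|S(A)\|^{1+\theta}$ for all $A$ near $B\times\R^k$ in $\CC_n$.
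\end{theorem}
\begin{proof}
We may assume that $k\ge1$. The form $Q_B$ is positive definite, since $\iota_eF_B=0$ would make $|F_B|$ constant in the direction $e$. So the span $V$ of the lowest $k$ eigenvectors of $Q_A$ is close to $V_0$. By Theorem \ref{prod} and a small rotation, it suffices to prove that $\nu_V^2\le C\|S(A)\|$.

If this fails, there is a sequence $A_i\to B\times\R^k$ with $\|S(A_i)\|=o(\nu_i^2)$. Let $e_i$ be a unit eigenvector of $Q_{A_i}$ for its $k$-th eigenvalue, which is at least $\nu_i^2/k$. Put $v_i=\iota_{e_i}F_{A_i}/\|\iota_{e_i}F_{A_i}\|$.

By Lemma \ref{interp}, $DS(A_i)=o(\nu_i)$ in $L^3$ and in $C^\infty_{loc}$. By Lemma \ref{lp}, the $v_i$ are bounded in $L^3$, so $\jx^2|v_i|^2$ is uniformly integrable. By (\ref{weitz}) and elliptic estimates, a subsequence converges to a form $v$ with
$$\|v\|=1,\qquad J_{B\times\R^k}v=-\tfrac12v,\qquad\int(|x|^2-2n+8)|v|^2\rho=0 .$$
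The last identity comes from Lemma \ref{ident}(b). Since $e_i$ is $Q_{A_i}$-orthogonal to the highest $m$ eigenvectors, $v$ is orthogonal to $\iota_eF_B$ for all $e\in\R^m$.

On the $dz$-components, $J_{B\times\R^k}\ge\frac12$, so these components of $v$ vanish. Expand $v$ in orthonormal Hermite polynomials:
$$v=\sum_I\psi_I(y)h_I(z),\qquad J_B\psi_I=-\tfrac12(1+|I|)\psi_I .$$
The sum is finite because $J_B$ is bounded below. Non-resonance gives $\psi_0=0$.

We have $\langle|z|^2h_I,h_I\rangle=2k+4|I|$. For $I\ne I'$, the product $\langle|z|^2h_I,h_{I'}\rangle$ vanishes unless $|I|\ne|I'|$, and in that case $\psi_I\perp\psi_{I'}$. Therefore
$$0=\sum_{|I|\ge1}\int_{\R^m}\big(|y|^2-2m+8+4|I|\big)|\psi_I|^2\rho .$$
Since $m\le6$, this forces $v=0$, a contradiction.
\end{proof}

\section{Convergence of the blow-ups}

In this section we prove the main theorem, using the notation of (\ref{flow})--(\ref{mono}). We first observe that a \L ojasiewicz inequality is needed only at a positive proportion of the scales.

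\begin{lemma}\label{conv}
Suppose that, for some $\theta\in(0,1)$, the inequality
\begin{equation}\label{good}
H\le C\sigma^{1+\theta}
\end{equation}
holds on a set of times whose intersection with $[\tau_0,\tau]$ has measure at least $c\tau$ for all large $\tau$, where $c>0$. Then $X$ is a point of convergence.
\end{lemma}
\begin{proof}
By (\ref{mono}), the function $H^{-(1-\theta)/(1+\theta)}$ is increasing, and its derivative has a positive lower bound on the given set. Hence $H\le C\tau^{-1-\kappa}$, where $\kappa=2\theta/(1-\theta)$. By H\"older's inequality,
$$\int_\tau^{2\tau}\sigma^\al\le\tau^{1-\al/2}(4H(\tau))^{\al/2}\le C\tau^{-\mu},\qquad\mu=\al(1+\kappa/2)-1 .$$
Fix $\al$ so that $\mu>0$. Summing over dyadic intervals and using (\ref{speed}), we see that $\hat A(\tau)$ converges to some $B\in\CC_n$ at the rate $\tau^{-\mu}$ in each $C^j(K)$. As $\int\sigma^2<\infty$, we have $S(B)=0$.

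By (\ref{typeI}) and the flow equation, the $A^\lambda$ are bounded in $C^\infty$ on compact subsets of $\R^n\times(-\infty,0)$. Any subsequential limit $\overline A$ is a Yang-Mills flow with $\overline A(\cdot,-1)=B$. Since $S(\hat A(\tau))\to0$, it satisfies $\partial_t\overline A=-\frac1{2t}\iota_xF$. We now argue as in \cite{we}. Contraction with $x$ shows that $\iota_x\overline A=0$ for all $t$, so the equation becomes
$$2t\,\partial_t\overline A_j+x^i\partial_i\overline A_j+\overline A_j=0 .$$
Its only solution with the given data is $|t|^{-1/2}B(x/\sqrt{|t|})$. So the whole family converges.
\end{proof}

\noindent\emph{Proof of (a).} Apply Theorem \ref{global} with $V=0$. Since $\liminf\sigma=0$, we have $\Theta(X)\in\mathcal V$. As $\mathcal V$ is finite, $\operatorname{dist}(\F(\hat A),\mathcal V)=|H-\lambda^2|$ for large $\tau$. So (\ref{good}) holds for all large $\tau$. \qed

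\medskip
\noindent\emph{Proof of (c).} Suppose that $\hat A(\tau_i)$ converges to a profile of the stated kind, with $\tau_i\to\infty$. Its energy is $\Theta(X)$. By Theorem \ref{loj} or Theorem \ref{nonres}, it has a neighbourhood $U$ such that (\ref{good}) holds whenever $\hat A(\tau)\in U$. At such times
$$-(H^\kappa)'\ge c\,\sigma^{2-(1-\kappa)(1+\theta)},$$
and the exponent lies in $(0,1)$ for small $\kappa>0$. By (\ref{speed}), the distance travelled in $C^j(K)$ from time $\tau_i$ until the first exit from $U$ is at most $C_{j,K}H(\tau_i)^\kappa$. So for large $i$ there is no exit, and Lemma \ref{conv} applies. \qed

\medskip
For (b), let $k=n-5\ge1$ and fix a small $\gamma>0$. Given $X\in Y\subset M$, say that an integer $j\ge1$ is \emph{spanning} for $(Y,X)$ if $\exp_X^{-1}(Y\cap B_{\gamma^j}(X))$ does not lie within distance $\gamma^{j+1}$ of any $(k-1)$-dimensional linear subspace of $T_XM$.

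\begin{lemma}\label{span}
There is $\theta_1\in(0,1)$ with the following property. Suppose that $\Theta\ge\Theta(X)-\eta$ on $Y$, where $0\le\eta\le1$, and that $j$ is large and spanning for $(Y,X)$. Then, for $\gamma^j\le\lambda\le2\gamma^j$,
$$\operatorname{dist}(\F(\hat A_X(\tau)),\mathcal V)\le C_\gamma(H+\sigma+\eta)^{1+\theta_1}.$$
\end{lemma}
\begin{proof}
We can choose points $X_i=\exp_X(\lambda p_i)\in Y$, for $1\le i\le k$, such that $|p_i|\le1$ and each $p_i$ is at distance at least $\gamma/2$ from the span of its predecessors.

Both $\F_{p_i}(\hat A_X(\tau))$ and $\F(\hat A_{X_i}(\tau))$ differ by $O(\lambda)$ from
$$\frac{\lambda^{4-n}}{2(4\pi)^{n/2}}\int_M|F(\cdot,T-\lambda^2)|^2\,e^{-d(X_i,\cdot)^2/4\lambda^2}\,dV .$$
Indeed, on $|x|\le\lambda^{-1/4}$ the rescaled metric differs from the Euclidean one by $O(\lambda^{3/2})$, so squared distances differ by $O(\lambda)$. The remaining region contributes less than any power of $\lambda$.

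Applying (\ref{mono}) at $X_i$, we get $\F_{p_i}(\hat A_X)\ge\Theta(X)-\eta-C\lambda$. Lemma \ref{ident}(c) then gives $Q(p_i,p_i)\le C(H+\sigma+\eta)^\al$. If $V$ is the span of the $p_i$, it follows that
$$\nu_V^2\le C_\gamma(H+\sigma+\eta)^\al .$$
Apply Theorem \ref{global}, with $\al$ chosen so that $1+\theta_1=\al(1+\theta)>1$.
\end{proof}

\begin{lemma}\label{cover}
Suppose that, for every $X\in Y$, the spanning integers for $(Y,X)$ have lower density zero. Then $\dim Y\le k-1+C/|\log\gamma|$, where $C$ depends only on $M$.
\end{lemma}
\begin{proof}
For $I\subset\{1,\dots,N-1\}$, let $Y_{N,I}$ be the set of $X\in Y$ whose spanning integers below $N$ are exactly those in $I$. Consider a ball of radius $\gamma^j$, with $j<N$, centred on $Y_{N,I}$. Its intersection with $Y_{N,I}$ is covered by balls of radius $\gamma^{j+1}$ centred on $Y_{N,I}$. We need at most $C\gamma^{-n}$ of these if $j\in I$, and at most $C\gamma^{1-k}$ otherwise.

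Let $Y_N$ be the union of the $Y_{N,I}$ with $\#I\le N/|\log\gamma|$. There are at most $2^N$ such sets $I$, and for each of them $\gamma^{-n\#I}\le e^{nN}$. So $Y_N$ is covered by $C_\gamma C_2^N\gamma^{-(k-1)N}$ balls of radius $\gamma^N$, where $C_2$ depends only on $M$. Each point of $Y$ lies in infinitely many $Y_N$. Summing over large $N$, we find that $\mathcal H^d(Y)=0$ for $d>k-1+\log C_2/|\log\gamma|$.
\end{proof}

\noindent\emph{Proof of (b).} Let $Z$ be the set of points which are not points of convergence. We cover $Z$ by countably many sets to which Lemma \ref{cover} applies.

First let $\Theta_0\in\mathcal V$, $Y=Z\cap\{\Theta=\Theta_0\}$ and $X\in Y$. If $j$ is large and spanning, Lemma \ref{span} with $\eta=0$ gives
$$H\le\lambda^2+C_\gamma(H+\sigma)^{1+\theta_1}\qquad\text{for }\gamma^j\le\lambda\le2\gamma^j .$$
Since $H\to0$, this implies (\ref{good}) on the corresponding interval of times. These intervals are disjoint and equally spaced, and have length $2\log2$. If the spanning integers had positive lower density, Lemma \ref{conv} would give $X\notin Z$. So their lower density is zero.

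Next, for each integer $l\ge1$, choose $\eta\in(0,1]$ with $C_\gamma\eta^{1+\theta_1}<1/l$. Divide the set $\{\operatorname{dist}(\Theta,\mathcal V)\ge1/l\}$ into finitely many sets $Y$, on each of which $\Theta$ varies by at most $\eta$. Suppose that some $X\in Y$ had infinitely many spanning integers. Since $\int\sigma^2<\infty$, we could choose times in the corresponding intervals along which $\sigma\to0$. Lemma \ref{span} would then give $\operatorname{dist}(\Theta(X),\mathcal V)\le C_\gamma\eta^{1+\theta_1}<1/l$, which is false.

Thus $\dim Z\le k-1+C/|\log\gamma|$. Letting $\gamma\to0$, we obtain $\dim Z\le n-6$. \qed

\begin{remark}\rm
By Lemma \ref{ident}(a) and compactness, $\F$ is small whenever $\|S\|+\nu_V^2$ is small for some $V$ of dimension $n-4$. The second half of the proof of (b), with $k=n-4$ and $\mathcal V=\{0\}$, therefore gives $\dim\{\Theta>0\}\le n-5$. This set contains the singular set, by \cite{we}.
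\end{remark}

\section{Examples}

For $5\le m\le9$, Weinkove \cite{we} found explicit profiles $W_m$ on $\R^m$ with structure group $SO(m)$ and $|F|=O(|x|^{-2})$. Part (c) shows that a Type I singularity in dimension $m$ which has $W_m$ as one limit has no other. The flow need not be equivariant.

The soliton with profile $W_5\times\R^{n-5}$ becomes singular along an $(n-5)$-plane. Greilhuber and Wallauch \cite[Theorem 1.1]{gw} show that, for $G=SO(5)$, the non-positive spectrum of $J_{W_5}$ consists of $-1$, with multiplicity one, and $-\frac12$, with multiplicity five. So $W_5$ is non-resonant. By their result and part (c), for $G=SO(5)$ and every $n\ge5$, a Type I singular point with one limit $W_5\times\R^{n-5}$ has a unique limit, including its axis.

Not every profile is covered by (c). On $\R^6$, take the direct sum of two copies of $W_5\times\R$ with different axes. This profile is neither decaying nor a product. We do not know whether a single point with such a limit must be a point of convergence, and the same applies to products over resonant profiles. Part (b) says only that in dimension six any exceptions form a set of dimension zero. The product of one exception with a flat torus would give an exceptional set of dimension at least $n-6$. So the bound in (b) cannot be lowered in any dimension without settling the six-dimensional case at every point.

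\end{document}
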